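\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\acz}{\mathsf{AC^0}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\Conv}{\mathrm{Conv}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\pparagraph}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Boolean convolution in constant depth:\\
Polynomial lower bounds with almost linearly many arbitrary gates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\eps>0$, the fast Fourier transform gives constant-depth threshold circuits with $N^{1+\eps}$ wires for the Boolean convolution of two $N$-bit vectors. We show that $\AND$, $\OR$ and $\mathsf{NOT}$ gates cannot match this: they need $N^{1+\Omega(1)}$ wires, with an exponent that does not depend on the depth. The previous bounds for depth three and above were at most $N\log N$.

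The bound holds even if the circuit also has $N^{1-\delta}$ gates computing \emph{arbitrary} functions, for any fixed $\delta>0$. This is nearly optimal, since it fails with $N^{1+\delta}$ threshold gates. Similarly, the Boolean product of two $N\times N$ matrices needs $N^{2+\Omega(1)}$ wires in constant depth, even with $N^{2-\delta}$ arbitrary gates.

Both results follow from an exponentially small bound on the probability that a small $\acz$ circuit correctly computes many matrix products at once. The proof combines H{\aa}stad's multi-switching lemma with a hypercontractive inequality for sparse disjoint sets.
\end{abstract}

\section{Introduction}

The \emph{Boolean convolution} $\Conv_N$ maps $a,b\in\zo^N$ to the $2N-1$ bits $\bigvee_{i+j=k}(a_i\wedge b_j)$. In other words, it computes the sumset of two subsets of $\{0,\dots,N-1\}$. It is also the basic step in pattern matching with wildcards \cite{FP74}. Convolution and Boolean matrix multiplication are the standard examples of problems that are defined by $\AND$ and $\OR$ but whose fast algorithms use arithmetic. Whether arithmetic is necessary is an old question; see \cite{DKS18,CLW26} for its history in the case of matrices.

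Constant-depth circuits give the question a precise form. If threshold gates are allowed, the fast Fourier transform with radix $N^{\Theta(\eps)}$ computes $\Conv_N$ in depth $O(1/\eps)$ with $N^{1+\eps}$ wires. The class $\acz$ of constant-depth $\AND/\OR/\mathsf{NOT}$ circuits cannot count exactly, but it can hash, sample and count approximately. Does $\Conv_N$ have $\acz$ circuits with $N^{1+\eps}$ wires for every $\eps>0$? To our knowledge, the best lower bound that applies is the following one, proved for circuits in which every gate is arbitrary.

\begin{theorem}[Cherukhin \cite{Che08}]\label{thm:che}
Depth-$d$ circuits for convolution need $\Omega(N^{3/2})$ wires for $d=2$ and $\Omega(N\log N)$ wires for $d=3$. For $d\geq4$ they need $\Omega(Nf_d(N))$ wires, where $f_d(N)=O(\log\log N)$ tends to infinity.\footnote{The theorem is stated for cyclic convolution over $\mathbb{F}_2$. Its proof uses only inputs in which one of the vectors has a single $1$, so it also applies to Boolean convolution.}
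\end{theorem}

We answer the question in the negative, in a stronger model. A \emph{circuit with $u$ arbitrary gates} is an $\AND/\OR/\mathsf{NOT}$ circuit that may also contain up to $u$ gates computing any Boolean functions. These gates have unbounded fan-in and may appear anywhere. The wires entering them are not counted.

\begin{theorem}[Main result]\label{thm:conv}
For every $\delta\in(0,1)$ there is $\eps=\Omega(\delta/\log(2/\delta))$ such that the following holds for all large $N$. Every circuit with $N^{1-\delta}$ arbitrary gates and depth at most $\eps\log N/\log\log N$ that computes $\Conv_N$ has at least $N^{1+\eps}$ wires.
\end{theorem}

\begin{theorem}\label{thm:bmm}
For the same $\delta$, $\eps$ and depth, and all large $N$, every circuit with $N^{2-\delta}$ arbitrary gates that computes the Boolean product of two $N\times N$ matrices has at least $N^{2+\eps}$ wires.
\end{theorem}

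\pparagraph{A nearly optimal number of arbitrary gates.}
The Fourier transform circuits above show that Theorem~\ref{thm:conv} is false with $N^{1+\delta}$ in place of $N^{1-\delta}$. It is false even if the extra gates are threshold gates and their wires are counted. So to approach linear size in constant depth, a circuit for convolution needs almost linearly many gates other than $\AND$ and $\OR$, however powerful those gates are.

\subsection{Prior lower bounds for convolution and matrix product}

For monotone circuits the naive algorithms are essentially optimal, both for matrix product \cite{Pat75,MG76} and for convolution \cite{GS17,Pat17}. Lingas \cite{Lin18} allows negated inputs, provided that every path passes through at most $\alpha\log N$ binary $\AND$ gates for a small constant $\alpha$. A single $\AND$ of $N$ literals already violates this condition.

For circuits in which all gates are arbitrary, Jukna \cite{Juk10} proved a cubic bound for matrix product over finite fields in depth two. Raz and Shpilka \cite{RS03} proved slightly superquadratic bounds in every constant depth. Drucker \cite{Dru12} showed that the method behind Theorem~\ref{thm:che} cannot give polynomial improvements beyond depth two. Table~\ref{tab:prior} collects the bounds for convolution.

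\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
 & Gates & Depth & Bound for $\Conv_N$\\ \hline
\cite{GS17,Pat17} & $\AND,\OR$, no negations & any & $N^{2-o(1)}$\\ \hline
\cite{Lin18} & binary $\AND,\OR$, negated inputs & $\AND$-depth $\alpha\log N$ & $\Omega(N^{2-4\alpha})$\\ \hline
\cite{Che08} & all arbitrary & $2$ & $\Omega(N^{3/2})$\\ \hline
\cite{Che08} & all arbitrary & constant $\geq3$ & $N\log N$ or less\\ \hline\hline
{\bf This work} & $\AND,\OR,\mathsf{NOT}$, $N^{1-\delta}$ arbitrary & $\eps\log N/\log\log N$ & $N^{1+\eps}$\\ \hline
\end{tabular}
\caption{Size lower bounds for Boolean convolution. In the last row $\eps>0$ depends only on $\delta$.}
\label{tab:prior}
\end{table}

Rossman \cite{Ros08} proved an $\acz$ lower bound of $n^{k/4}$ for $k$-clique, whose exponent is independent of the depth. His method has been extended to other patterns \cite{Ama10,LRR17}, and recently to orthogonal vectors, $k$-XOR, $k$-SUM and large hypercliques \cite{CLSS26,Lin26,Chu26}. For triangles, the pattern that corresponds to matrix product, these bounds do not exceed the input length.

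\subsection{Main technical contribution: exponentially small success probability}

Let $\MM^r_{n,M}$ be the function that computes $r$ Boolean matrix products on disjoint inputs, each of an $n\times M$ matrix by an $M\times n$ matrix. It has $rn^2$ outputs. A circuit is \emph{correct} on an input if all of its outputs are.

\begin{theorem}\label{thm:tech}
There is an absolute constant $C_0\ge1$ with the following property. Let $\lambda\geq16$, $t\geq2$ and $n,r,d\geq1$ be integers, and put
\[
M=(200\lambda^2)^t,\qquad \Lambda=\big(\log(rn^2M)\big)^{C_0d}.
\]
There is a distribution on inputs of $\MM^r_{n,M}$ such that, for every integer $1\leq u\leq r/(\Lambda M^2)$, every depth-$d$ $\AND/\OR/\mathsf{NOT}$ circuit with at most
\[
(rn^22^t)^{1-2/\lambda}/\Lambda
\]
wires is correct with probability less than $2^{-u}$.
\end{theorem}

The gain over the number of outputs is the factor $2^t$, which is a fixed power of $M$. The bound $2^{-u}$ lets us remove $u$ arbitrary gates by guessing their values, in the spirit of \cite{LS11}. Appendix~\ref{sec:embed} packs many matrix products into one convolution, or one matrix product, with almost no waste. Appendix~\ref{sec:derive} then deduces Theorems~\ref{thm:conv} and~\ref{thm:bmm}.

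\subsection{Limits of the result}

Our exponents are small, and far from the quadratic and cubic costs of the naive circuits. The hard distribution cannot give much more. Under it, the expected number of products $A_{ik}\wedge B_{kj}$ that equal $1$ is exactly $rn^22^t$, so Theorem~\ref{thm:tech} nearly matches the cost of listing them. Also, we count wires, and the proof does not bound the number of gates.

\subsection{The high-level structure of the argument}

We generate the matrices from independent random labels, one for each row, each column and each inner index. Suppose that a small circuit is correct on a set $\calG$ of labelings of probability at least $2^{-u}$. Draw a labeling from $\calG$. In one of the $r$ products, choose a row $i$, a column $j$ and an inner index $k$, together with a new label for each. We call these three \emph{pieces} a \emph{plant}. The new labels are correlated so that $A_{ik}=B_{kj}=1$. The proof has three ingredients.

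\begin{enumerate}
\item[(1)] {\bf The circuit simplifies.} An input bit depends on at most two pieces. If an output depends on all three, then some gate combines two functions that each miss a piece. Apart from a small exceptional set, the plants on which a given gate does this lie in a few very small \emph{forks}. A fork is the conjunction of two conditions, each involving only two pieces.
\item[(2)] {\bf The product depends on all three pieces.} With constant probability, entry $(i,j)$ of the product does depend on all three.
\item[(3)] {\bf Small forks rarely contain the plant.} Hence many forks are needed, and so many wires.
\end{enumerate}

These are proved in Sections~\ref{sec:simplify}, \ref{sec:target} and~\ref{sec:forks}.

\subsection{How this work differs from \cite{Ros08,Ama10,LRR17}}

The idea of locating the gate at which a circuit first depends on a large part of a planted structure is Rossman's \cite{Ros08}. We use it in the fan-in-two form of \cite{Ama10,LRR17}. Those papers plant into inputs with independent entries, which is not enough here. If the entries are independent and equally distributed, and unique witnesses are common, then only about $n^2$ of the products $A_{ik}\wedge B_{kj}$ equal $1$.

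We instead label rows and columns by $t$-tuples of sparse sets. Two random sets meet in two points on average, whereas two planted sets meet in exactly one, as in Razborov's distribution for disjointness \cite{Raz92}. This produces the factor $2^t$. A circuit could try to find the unusual pairs by hashing the labels. We rule this out by hypercontractivity, as is done in lower bounds for locality-sensitive hashing \cite{MNP07,AK20}.

The second difference is that we condition on an event of probability $2^{-u}$, after which a gate need not have low sensitivity. The multi-switching lemma \cite{Has14,IMP12} shows that the excess sensitivity of \emph{all} the gates lies in one common small set, which the plant usually avoids. That lemma has previously given exponentially small bounds for circuits with few symmetric or threshold gates \cite{ST18} and for multi-output circuits \cite{BKST19}. The functions in those results are outside $\acz$, whereas ours has polynomial-size circuits of depth two.

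\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the logarithm to base $2$. A circuit has variables and constants at its leaves, and $\AND$ and $\OR$ gates of unbounded positive fan-in. Any wire may be negated. The random restriction $\calR_q$ leaves each variable free with probability $q$ and otherwise sets it to a uniform bit, independently. A \emph{common $\ell$-partial tree} for a family of functions is a decision tree with unlabeled leaves such that, at every leaf, every function in the family has decision tree depth at most $\ell$.

\begin{theorem}[H{\aa}stad's multi-switching lemma \cite{Has14}]\label{thm:has}
Consider at most $s$ CNFs and DNFs of width at most $w$, and let $2^\ell\geq2s$. After a restriction from $\calR_q$, they fail to have a common $\ell$-partial tree of depth $\tau$ with probability at most $s(24qw)^\tau$.
\end{theorem}

\subsection{The hard distribution}

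Fix $\lambda,t,n,r$ as in Theorem~\ref{thm:tech}, and put
\[
p=1/\lambda,\quad \kappa=2/\lambda,\quad m=2\lambda^2,\quad Q=10^t,\quad V=rn^2M,\quad H=V^4.
\]
Thus $mp^2=2$ and $M=m^tQ^2$. We call the $r$ products \emph{copies}. Each copy has $n$ row \emph{slots}, $n$ column slots and $M$ inner slots. An inner slot is a pair $k=(e,f)\in[m]^t\times[Q^2]$, and $e$ is its \emph{cell}.

\pparagraph{Labels.}
A \emph{labeling} $\omega$ assigns a label to every slot of every copy. Under the \emph{null} distribution the labels are independent and are drawn as follows.
\begin{itemize}
\item A row label is $(X,\xi)$. Here $X=(X_1,\dots,X_t)$, each $X_h\subseteq[m]$ contains each element independently with probability $p$, and $\xi\in[Q]^H$ is uniform. We write $e\in X$ if $e_h\in X_h$ for all $h$.
\item A column label $(Y,\eta)$ has the same distribution.
\item An inner label $(w,\alpha,\beta)$ is uniform in $[H]\times[Q]\times[Q]$.
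\end{itemize}
If row $i$, column $j$ and inner slot $k=(e,f)$ of a copy carry these labels, then in that copy
\[
A_{ik}=1\iff e\in X\text{ and }\xi_w=\alpha,
\qquad
B_{kj}=1\iff e\in Y\text{ and }\eta_w=\beta.
\]
The distribution in Theorem~\ref{thm:tech} is that of the input defined by a null labeling. From now on we regard functions of the input as functions of the labeling.

\pparagraph{Plants.}
A \emph{piece} is a slot together with a label for it. A \emph{plant} $(c,x,y,z)$ consists of a copy $c\in[r]$ and three pieces
\[
x=(i,X,\xi),\qquad y=(j,Y,\eta),\qquad z=(k,w,\alpha,\beta),\quad k=(e,f).
\]
We use two distributions on plants. In both, $c,i,j,k$ are independent and uniform. Under $\pi$, the three labels are independent and null. Under $\mu$, they are drawn as follows.
\begin{itemize}
\item For each $h$, put $e_h$ in both $X_h$ and $Y_h$. Independently, put each other element of $[m]$ in $X_h$ only, in $Y_h$ only, or in neither, with probabilities $p$, $p$ and $1-2p$.
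\item Choose $\xi,\eta,w$ independently and uniformly, and set $\alpha=\xi_w$ and $\beta=\eta_w$.
\end{itemize}
We also write $\pi$ and $\mu$ for their marginals.

Given $\omega$ and a plant, we may write any subset of the three pieces into copy $c$ of $\omega$, replacing the old labels. This gives eight labelings, the \emph{corners}. A function \emph{depends on} a piece if it takes different values on two corners that differ only in that piece. The plant is \emph{critical for $\omega$} if entry $(i,j)$ of the $c$th product depends on all three pieces.

A \emph{fork} is a set of plants of the form
\[
\{(c,x,y,z):\ (c,P_1,P_2)\in F\text{ and }(c,P_1,P_3)\in F'\},
\]
where $(P_1,P_2,P_3)$ is a fixed ordering of $(x,y,z)$ and $F,F'$ are arbitrary sets. Its \emph{center} is $P_1$.

\section{Ingredient (1): Simplifying the circuit}\label{sec:simplify}

\begin{lemma}\label{lem:cover}
There is $\Lambda_1=(\log V)^{O(d)}$ with the following property. Let $C$ be a depth-$d$ circuit with $S\leq V$ wires, and let $\calG$ be the set of labelings on which it is correct. Suppose that $\calG$ has null probability at least $2^{-u}$, where $u\geq1$ is an integer. Then for every $\omega\in\calG$ there are a set $W_\omega$ of plants and at most $12S$ forks such that:
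\begin{enumerate}
\item[(i)] every plant that is critical for $\omega$ lies in $W_\omega$ or in one of the forks;
\item[(ii)] each of the forks has $\pi$-measure at most $\Lambda_1/V$;
\item[(iii)] $\E[\pi(W_\omega)\mid\omega\in\calG]\leq\Lambda_1u/r$.
\end{enumerate}
\end{lemma}

We need Theorem~\ref{thm:has} for all gates of a circuit at once. The following round-by-round derivation is taken from Servedio and Tan \cite[Section 3]{ST18}.

\begin{corollary}\label{cor:switch}
Consider a circuit of depth $D$ with at most $s$ gates. Let $\ell=\lceil\log 2s\rceil$ and $q=(48\ell)^{-D}$, and let $\tau\geq1$ be an integer. After a restriction from $\calR_q$, the gates have a common $\ell$-partial tree of depth at most $2^D\tau$, except with probability $Ds2^{-\tau}$.
\end{corollary}

\begin{proof}
Apply $D$ independent restrictions from $\calR_{1/(48\ell)}$ in turn. Suppose that after $j$ rounds the gates of depth at most $j$ have a common $\ell$-partial tree of depth at most $(2^j-1)\tau$. At each leaf, the gates of depth $j+1$ are CNFs and DNFs of width at most $\ell$. In the next round, apply Theorem~\ref{thm:has} at every leaf with depth $2^j\tau$. Some leaf fails with probability at most $2^{(2^j-1)\tau}\cdot s2^{-2^j\tau}=s2^{-\tau}$. If none fails, attaching the new trees gives depth at most $(2^{j+1}-1)\tau$.
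\end{proof}

The rest of this section proves Lemma~\ref{lem:cover}. Replace each gate of $C$ by a chain of binary gates. This gives a circuit $C'$ with at most $S$ binary gates, each computing the $\AND$ or $\OR$ of some of the inputs to a gate of $C$. A \emph{node} is a gate or a leaf of $C'$. Put
\[
D=d+5,\quad s=20V,\quad \tau=u+\lceil\log(Dsr)\rceil,
\]
take $\ell$ and $q$ from Corollary~\ref{cor:switch}, and let $T=2^D\tau+\ell$.

\pparagraph{First step: One exceptional set for all gates.}
Let $\omega,\omega'$ be independent null labelings. Let $L$ contain each slot of each copy independently with probability $q$. For $J\subseteq L$, let $\omega^J$ agree with $\omega'$ on $J$ and with $\omega$ elsewhere. Call a set $\Pi$ of slots \emph{good} if $|\Pi|\leq T$ and the following hold, viewing $J\subseteq L\setminus\Pi$ as a Boolean input:
\begin{itemize}
\item for every node $g$, the function $J\mapsto g(\omega^J)$ has decision tree depth at most $\ell$;
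\item the function $J\mapsto\mathbf 1_{\calG}(\omega^J)$ is constant.
\end{itemize}
We claim that a good set exists except with probability $2^{-u}/r$.

To see this, draw independent null labelings $\omega_0,\omega_1$ and a uniform bit $v_\sigma$ for every slot $\sigma$. Let $\omega$ take its label at $\sigma$ from $\omega_{v_\sigma}$, and let $\omega'$ take it from $\omega_{1-v_\sigma}$. Then $(\omega,\omega')$ has the right distribution, and passing to $\omega^J$ flips the bits of $v$ in $J$.

Fix $\omega_0$ and $\omega_1$. Each of the $2rnM$ input bits is a function of two bits of $v$, so it is a DNF with at most five gates. Two further layers compute the true products, and two more compare them with the outputs of $C$. Hence all nodes, together with $\mathbf 1_{\calG}$, are computed in one circuit in $v$ with depth at most $D$ and at most $s$ gates.

Fixing $v$ outside $L$ is a restriction from $\calR_q$. So the tree of Corollary~\ref{cor:switch} exists except with probability $Ds2^{-\tau}\leq2^{-u}/r$. Follow it on input $v$, and at the leaf follow the depth-$\ell$ tree for $\mathbf 1_{\calG}$. The queried slots form a good set, which proves the claim.

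For each $(\omega,\omega',L)$ that has a good set, fix one, and let $Z\subseteq[r]$ be the set of copies that it meets. If there is none, let $Z=[r]$. Conditioning on $\omega\in\calG$ multiplies probabilities by at most $2^u$. Therefore, with $\zeta(\omega)=\E_{\omega',L}|Z|/r$,
\begin{equation}\label{eq:zeta}
\E[\zeta(\omega)\mid\omega\in\calG]\leq(T+1)/r.
\end{equation}

\pparagraph{Second step: Safe pairs.}
The set $Z$ depends on the new labels $\omega'$, whereas the forks must depend only on $\omega$. We remove this dependence by averaging. Fix $\omega\in\calG$. Probabilities below are over $(\omega',L)$.

A piece is \emph{available} in copy $c$ if its slot in that copy lies in $L$ and $\omega'$ gives that slot the label of the piece. Given a copy $c$ and $j\leq3$ pieces of different kinds, define their \emph{risk} to be
\[
\Pr[\,c\in Z\mid\text{all $j$ pieces are available in copy $c$}\,].
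\]
Averaging over null labels for the pieces gives $\Pr[c\in Z\mid\text{the $j$ slots lie in }L]\leq\Pr[c\in Z]/q^j$. So the mean risk under $\pi$ is at most $\zeta(\omega)/q^j$.

Call a pair of pieces in a copy \emph{safe} if its risk is at most $1/2$. Let $W_\omega$ consist of the plants that contain an unsafe pair or have a corner outside $\calG$. If all three pieces are available and $c\notin Z$, then every corner lies in $\calG$. So a plant with a corner outside $\calG$ has risk $1$. By Markov's inequality,
\[
\pi(W_\omega)\leq3\cdot\frac{2\zeta(\omega)}{q^2}+\frac{\zeta(\omega)}{q^3}\leq\frac{7\zeta(\omega)}{q^3}.
\]
Together with (\ref{eq:zeta}) this gives (iii), because $7(T+1)/q^3\leq u(\log V)^{O(d)}$.

\pparagraph{Third step: The forks.}
Choose a gate of $C'$, an ordering $(g,g')$ of its two children, and an ordering $(P_1,P_2,P_3)$ of the pieces. There are at most $12S$ choices. Each defines a fork:
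\begin{itemize}
\item $F$ consists of the safe $(c,P_1,P_2)$ such that $g$ depends on both pieces, on the four corners that these two pieces generate;
\item $F'$ consists of the safe $(c,P_1,P_3)$ such that $g'$ depends on $P_3$, on the four corners that these two pieces generate.
\end{itemize}

To prove (i), take a critical plant outside $W_\omega$. The circuit is correct at all eight corners, so one of its outputs depends on all three pieces. No leaf does. Hence some gate of $C'$ depends on all three pieces while neither of its children does. Each piece affects at least one child, so one child $g$ depends on exactly two pieces. The other child $g'$ depends on the remaining piece, which we call $P_3$. It is independent of at least one of the first two, which we call $P_2$. Since $g$ does not depend on $P_3$ and $g'$ does not depend on $P_2$, the plant lies in the corresponding fork.

To prove (ii), let $n_1,n_2,n_3$ be the numbers of slots per copy of the three kinds, so that $rn_1n_2n_3=V$. For an outcome $(\omega',L)$, count the available pairs $(c,P_1,P_2)\in F$ with $c\notin Z$. Consider the depth-$\ell$ tree for $J\mapsto g(\omega^J)$. One slot $\sigma$ of such a pair must be queried on input $\emptyset$. The other must be queried on input $\emptyset$ or on input $\{\sigma\}$. So the count is at most $2\ell^2$. Since the pairs in $F$ are safe, the expected count is at least $\frac12q^2rn_1n_2\,\pi(F)$. Thus
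\[
\pi(F)\leq\frac{4\ell^2}{q^2rn_1n_2}.
\]

Next fix $(c,P_1)$, let $\sigma$ be the slot of $P_1$, and let $F'_{c,P_1}$ be the set of $P_3$ with $(c,P_1,P_3)\in F'$. Condition on $P_1$ being available. If $c\notin Z$, count the available $P_3\in F'_{c,P_1}$; otherwise let the count be zero. The tree for $g'$ queries the slot of each such $P_3$ on input $\emptyset$ or $\{\sigma\}$, so the count is at most $2\ell$. By safety its conditional expectation is at least $\frac12qn_3\,\pi(F'_{c,P_1})$. Thus
\[
\pi(F'_{c,P_1})\leq\frac{4\ell}{qn_3}\qquad\text{for every }(c,P_1).
\]
The pieces are independent under $\pi$, so the fork has measure at most $16\ell^3/(q^3V)$. This proves (ii), and with it Lemma~\ref{lem:cover}. \qed

\section{Ingredient (2): The product depends on all three pieces}\label{sec:target}

\begin{lemma}\label{lem:critical}
Let $\calG$ have null probability at least $2^{-u}$, where $u\leq r/10^4$. Draw a null labeling $\omega$ conditioned on $\calG$, and independently draw a plant from $\mu$. The plant is critical for $\omega$ with probability at least $1/4$.
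\end{lemma}

\begin{proof}
First suppose that $\omega$ is null, with no conditioning. For $R\subseteq\{x,y,z\}$, let $o_R$ be entry $(i,j)$ of the $c$th product at the corner where the pieces in $R$ are written in. By construction $o_{xyz}=1$.

The only cell that belongs to both $X$ and $Y$ is $e$. With $x$ and $y$ written in, each of the $Q^2$ inner slots of this cell is a witness for $(i,j)$ with probability $Q^{-2}$, independently. So $o_{xy}=0$ with probability $(1-Q^{-2})^{Q^2}\geq1/3$.

The string in the old label of row $i$ is uniform, and it is independent of both the old and the new label of $k$. So, except with probability $2/Q$, we have $A_{ik}=0$ at both corners $\{y\}$ and $\{y,z\}$. In that case $o_y=o_{yz}$. Symmetrically, $o_x=o_{xz}$ except with probability $2/Q$.

Suppose that all three events occur. The entry depends on $z$, because $o_{xy}\neq o_{xyz}$. It depends on $x$, because the common value $o_y=o_{yz}$ differs from one of $o_{xy}$ and $o_{xyz}$. Likewise it depends on $y$. Since $Q\geq100$, the plant is critical with probability at least $1/3-4/Q\geq0.29$.

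Now condition on $\calG$. The conditioned distribution has relative entropy at most $u$ with respect to the null distribution, which is a product over the copies. So the relative entropies of its $r$ marginals sum to at most $u$. By Pinsker's inequality and concavity, their average statistical distance from null is at most $\sqrt{u/r}\leq0.01$. Whether a plant is critical depends on $\omega$ only through copy $c$, and $c$ is uniform. So the probability drops by at most $0.01$.
\end{proof}

\section{Bounding the probability that a fork contains the plant}\label{sec:forks}

\subsection{Sparse disjoint sets are nearly independent}

\begin{lemma}\label{lem:hyper}
Let $U=(U_1,U_2,\dots)$ and $U'=(U'_1,U'_2,\dots)$ be finite sequences such that the pairs $(U_h,U'_h)$ are independent of one another. Suppose that each pair either has independent components, or equals $(1,0)$, $(0,1)$, $(0,0)$ with probabilities $p$, $p$, $1-2p$. Then for all sets $F,F'$,
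\[
\Pr[U\in F,\ U'\in F']\leq\big(\Pr[U\in F]\Pr[U'\in F']\big)^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the $L^\nu$ norm with $\nu=1/(1-\kappa)$. It suffices to show that
\begin{equation}\label{eq:hyper}
\E[f(U)g(U')]\leq\|f\|\,\|g\|\qquad\text{for all }f,g\geq0.
\end{equation}
This inequality extends from single pairs to sequences by induction. Apply it to the last pair with the others fixed, and then apply the inductive hypothesis to the two resulting partial norms. For a pair with independent components it holds because $\E f\leq\|f\|$.

Consider a pair of the second kind. Scale so that $\E f=\E g=1$, and write $f(1)=1+a$ and $g(1)=1-b$. Comparing the joint distribution with the product of its marginals gives
\[
\E[fg]=1-p^2\big(f(1)-f(0)\big)\big(g(1)-g(0)\big)=1+\frac{p^2}{(1-p)^2}\,ab.
\]
If $ab\leq0$ we are done, since $\|f\|,\|g\|\geq1$. Otherwise, exchanging $f$ and $g$ if necessary, we have $a>0$ and $0<b\leq1$. As $p/(1-p)^2\leq\kappa$, it follows that $\ln\E[fg]\leq\kappa pab$.

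Let $\phi(a)=(1+a)\ln(1+a)-a$, which is nonnegative on $[-1,\infty)$. The maximum of $ab-\phi(a)$ over $a$ is $e^b-1-b$, and
\[
e^b-1-b=\sum_{j\geq2}\frac{b^j}{j!}\leq\sum_{j\geq2}\frac{b^j}{j(j-1)}=\phi(-b).
\]
So $ab\leq\phi(a)+\phi(-b)$. Moreover $\E[f\ln f]=\E[\phi(f-1)]\geq p\phi(a)$, and likewise $\E[g\ln g]\geq p\phi(-b)$. Hence
\[
\ln\E[fg]\leq\kappa\E[f\ln f]+\kappa\E[g\ln g].
\]
Finally, Jensen's inequality for the probability density $f$ gives
\[
\ln\|f\|=\tfrac1\nu\ln\E[f\cdot f^{\nu-1}]\geq\tfrac{\nu-1}{\nu}\E[f\ln f]=\kappa\E[f\ln f].
\]
The same holds for $g$, and (\ref{eq:hyper}) follows.
\end{proof}

Let $\rho(X,Y)=\mu(X,Y)/\pi(X,Y)$, and let $\calT$ be the event that $\rho(X,Y)\leq100\cdot5^t$.

\begin{fact}\label{fact:typical}
We have $\mu(\calT)\geq0.99$. For every set $W$ of plants, $\mu(W\cap\calT)\leq100M^2\pi(W)$.
\end{fact}

\begin{proof}
On the support of $\mu$, the ratio $\rho$ is a product over the $t$ coordinates. In each coordinate, the common element contributes $1/(mp^2)=1/2$. Each of the other $m-1$ elements contributes an independent factor whose mean under $\mu$ is
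\[
\frac{2p^2}{p(1-p)}+\frac{(1-2p)^2}{(1-p)^2}=1+\frac{p^2}{(1-p)^2}.
\]
Since $p\leq1/16$, we get $\E_\mu\rho\leq\big(\frac12\exp(2/(1-p)^2)\big)^t\leq5^t$. Markov's inequality gives the first claim.

Under $\mu$, the pieces $x,y$ determine $e$, and together with $w$ they determine $\alpha$ and $\beta$. So on its support $\mu$ has density $\rho\,m^tQ^2=\rho M$ with respect to $\pi$. The second claim follows because $5^t\leq M$.
\end{proof}

\subsection{The bound for one fork}

\begin{lemma}\label{lem:fork}
Every fork $E$ satisfies
\[
\mu(E\cap\calT)\leq100\left(\frac{\pi(E)M}{2^t}\right)^{1-\kappa}+V^{-2}.
\]
\end{lemma}

\begin{proof}
Put $\theta=\pi(E)M/2^t$. We may assume that $\theta\leq1$.

\emph{Center $z$.} The pair $(c,z)$ has the same distribution under $\mu$ as under $\pi$. Fix it, so that $E$ becomes a product set $F_{c,z}\times F'_{c,z}$ of pairs $(x,y)$. Under $\mu$, the piece $x$ is now distributed as a null piece conditioned on $e\in X$ and $\xi_w=\alpha$. This event has probability $p^t/Q$, and the same holds for $y$.

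The conditional distribution of $(x,y)$ satisfies the hypothesis of Lemma~\ref{lem:hyper}. The pairs $(i,j)$ and $(\xi,\eta)$ have independent components, and the $t(m-1)$ remaining membership pairs are of the second kind. Therefore
\[
\mu(E\mid c,z)\leq\Big(Q^2p^{-2t}\,\pi(F_{c,z})\,\pi(F'_{c,z})\Big)^{1-\kappa}.
\]
We have $Q^2p^{-2t}=M/2^t$, and the mean of $\pi(F_{c,z})\pi(F'_{c,z})$ is $\pi(E)$. By concavity, $\mu(E)\leq\theta^{1-\kappa}$.

\emph{Center $x$.} Write $E$ as $\{(c,x,y)\in F,\ z\in F'_{c,x}\}$. Given $(c,x,y,e)$, the probability under $\mu$ that $z\in F'_{c,x}$ is
\[
G=\frac1H\sum_{w\in[H]}\Pr_f\big[((e,f),w,\xi_w,\eta_w)\in F'_{c,x}\big].
\]
This depends on $y$ only through $\eta$, which is uniform and independent of $(c,x,e)$. Fix $(c,x,e)$. Then $G$ is an average of $H$ independent variables in $[0,1]$, so
\[
\E_\eta\big|G-\E_\eta G\big|\leq H^{-1/2}=V^{-2}.
\]
Moreover, $\E_\eta G$ is the null probability of $F'_{c,x}$ conditioned on the cell being $e$ and on $\alpha=\xi_w$. So $\E_\eta G\leq m^tQ\,\pi(F'_{c,x})$.

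On $\calT$, the $\mu$-marginal of $(c,x,y)$ has density at most $100\cdot5^t$ with respect to $\pi$. Hence
\begin{align*}
\mu(E\cap\calT)=\E_\mu[\mathbf 1_F\mathbf 1_{\calT}\,G]
&\leq m^tQ\,\E_\mu\big[\mathbf 1_F\mathbf 1_{\calT}\,\pi(F'_{c,x})\big]+V^{-2}\\
&\leq100\cdot5^tm^tQ\,\pi(E)+V^{-2}.
\end{align*}
Since $Q=10^t$, we have $5^tm^tQ=M/2^t$. So the bound equals $100\theta+V^{-2}$, which suffices. Center $y$ is symmetric.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tech}}

We may assume that $\Lambda_1\geq1$. Choose $C_0$ so that $\Lambda\geq10^5\Lambda_1$. Suppose that a circuit with $S\leq(rn^22^t)^{1-\kappa}/\Lambda$ wires is correct on a set $\calG$ of null probability at least $2^{-u}$. Note that $S\leq V$ and $u\leq r/10^4$.

Draw $\omega$ conditioned on $\calG$, and independently draw a plant from $\mu$. By Lemma~\ref{lem:cover}, a critical plant lies outside $\calT$, or in $W_\omega\cap\calT$, or in $E\cap\calT$ for one of at most $12S$ forks $E$ with $\pi(E)\leq\Lambda_1/V$. By Fact~\ref{fact:typical} and Lemma~\ref{lem:fork}, the plant is critical with probability at most
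\[
0.01+100M^2\,\frac{\Lambda_1u}{r}+12S\left(\frac{100\Lambda_1}{(rn^22^t)^{1-\kappa}}+V^{-2}\right)
\leq0.01+\frac{1300\Lambda_1}{\Lambda}+\frac{12}{V}<\frac14.
\]
This contradicts Lemma~\ref{lem:critical}. \qed

\begin{thebibliography}{CKSU05}
\small
\bibitem[AK20]{AK20} T.~D. Ahle and J.~B.~T. Knudsen. Subsets and supermajorities: optimal hashing-based set similarity search. FOCS 2020.
\bibitem[Ama10]{Ama10} K.~Amano. $k$-subgraph isomorphism on $\acz$ circuits. \emph{Computational Complexity} 19, 2010.
\bibitem[AV18]{AV18} J.~Alman and V.~Vassilevska Williams. Further limitations of the known approaches for matrix multiplication. ITCS 2018.
\bibitem[Beh46]{Beh46} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32, 1946.
\bibitem[BKST19]{BKST19} A.~Bene Watts, R.~Kothari, L.~Schaeffer and A.~Tal. Exponential separation between shallow quantum circuits and unbounded fan-in shallow classical circuits. STOC 2019.
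\bibitem[Che08]{Che08} D.~Yu. Cherukhin. Lower bounds for Boolean circuits with finite depth and arbitrary gates. ECCC report, 2008.
\bibitem[Chu26]{Chu26} N.~Chukhin. Exhaustive search is hard to beat in constant depth for hyperclique and orthogonal vectors. arXiv:2611.06231.
\bibitem[CKSU05]{CKSU05} H.~Cohn, R.~Kleinberg, B.~Szegedy and C.~Umans. Group-theoretic algorithms for matrix multiplication. FOCS 2005.
\bibitem[CLSS26]{CLSS26} T.~Choudhury, N.~Limaye, K.~Sreenivasaiah and S.~Srinivasan. New and improved concrete lower bounds for orthogonal vectors. arXiv:2607.23799.
\bibitem[CLW26]{CLW26} P.~Cui, Y.~Liu and D.~P. Woodruff. Combinatorial Boolean matrix multiplication in $n^3/2^{\Omega(\sqrt{\log n})}$ time. arXiv:2611.06717.
\bibitem[Cop97]{Cop97} D.~Coppersmith. Rectangular matrix multiplication revisited. \emph{J. Complexity} 13, 1997.
\bibitem[CW90]{CW90} D.~Coppersmith and S.~Winograd. Matrix multiplication via arithmetic progressions. \emph{J. Symbolic Comput.} 9, 1990.
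\bibitem[DKS18]{DKS18} D.~Das, M.~Kouck\'y and M.~Saks. Lower bounds for combinatorial algorithms for Boolean matrix multiplication. STACS 2018.
\bibitem[Dru12]{Dru12} A.~Drucker. Limitations of lower-bound methods for the wire complexity of Boolean operators with arbitrary gates. CCC 2012.
\bibitem[FP74]{FP74} M.~J. Fischer and M.~S. Paterson. String-matching and other products. \emph{SIAM--AMS Proceedings} 7, 1974.
\bibitem[GS17]{GS17} M.~I. Grinchuk and I.~S. Sergeev. Thin circulant matrices and lower bounds on the complexity of some Boolean operators. arXiv:1701.08557.
\bibitem[H{\aa}s14]{Has14} J.~H{\aa}stad. On the correlation of parity and small-depth circuits. \emph{SIAM J. Comput.} 43, 2014.
\bibitem[IMP12]{IMP12} R.~Impagliazzo, W.~Matthews and R.~Paturi. A satisfiability algorithm for $\acz$. SODA 2012.
\bibitem[Juk10]{Juk10} S.~Jukna. Entropy of operators or why matrix multiplication is hard for depth-two circuits. \emph{Theory Comput. Syst.} 46, 2010.
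\bibitem[Lin18]{Lin18} A.~Lingas. Small normalized Boolean circuits for semi-disjoint bilinear forms require logarithmic conjunction-depth. CCC 2018.
\bibitem[Lin26]{Lin26} H.~Lin. Fine-grained $\acz$ lower bounds for $k$-OV, $k$-XOR, and $k$-SUM via colored subgraph isomorphism. arXiv:2608.08578.
\bibitem[LRR17]{LRR17} Y.~Li, A.~Razborov and B.~Rossman. On the $\acz$ complexity of subgraph isomorphism. \emph{SIAM J. Comput.} 46, 2017.
\bibitem[LS11]{LS11} S.~Lovett and S.~Srinivasan. Correlation bounds for poly-size $\acz$ circuits with $n^{1-o(1)}$ symmetric gates. RANDOM 2011.
\bibitem[MG76]{MG76} K.~Mehlhorn and Z.~Galil. Monotone switching circuits and Boolean matrix product. \emph{Computing} 16, 1976.
\bibitem[MNP07]{MNP07} R.~Motwani, A.~Naor and R.~Panigrahy. Lower bounds on locality sensitive hashing. \emph{SIAM J. Discrete Math.} 21, 2007.
\bibitem[Pat75]{Pat75} M.~S. Paterson. Complexity of monotone networks for Boolean matrix product. \emph{Theoret. Comput. Sci.} 1, 1975.
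\bibitem[Pat17]{Pat17} M.~S. Paterson. Lower bound for monotone Boolean convolution. arXiv:1708.03523.
\bibitem[Raz92]{Raz92} A.~Razborov. On the distributional complexity of disjointness. \emph{Theoret. Comput. Sci.} 106, 1992.
\bibitem[Ros08]{Ros08} B.~Rossman. On the constant-depth complexity of $k$-clique. STOC 2008.
\bibitem[RS78]{RS78} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. \emph{Colloq. Math. Soc. J\'anos Bolyai} 18, 1978.
\bibitem[RS03]{RS03} R.~Raz and A.~Shpilka. Lower bounds for matrix product in bounded depth circuits with arbitrary gates. \emph{SIAM J. Comput.} 32, 2003.
\bibitem[ST18]{ST18} R.~A. Servedio and L.-Y. Tan. Luby--Veli\v{c}kovi\'c--Wigderson revisited: improved correlation bounds and pseudorandom generators for depth-two circuits. RANDOM 2018.
\end{thebibliography}

\appendix

\section{Packing matrix products into one convolution or one product}\label{sec:embed}

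A \emph{projection} of a multi-output function is obtained by setting some inputs to $0$, renaming the others, and discarding some outputs. This does not increase the depth, the number of wires or the number of arbitrary gates.

The first lemma is a form of the Coppersmith--Winograd construction for rectangular matrices \cite{CW90,Cop97}, placed inside a group in the manner of \cite{CKSU05,AV18}. We need it over the integers and without cancellation, so we prove it directly.

\begin{lemma}\label{lem:cw}
Let $s$ be a large integer and $N_0=256^{512s}$. There are $r_0$ and $n$ with $r_0n^2\geq N_0/s^{O(1)}$ such that $\MM^{r_0}_{n,M}$ is a projection of $\Conv_{N_0}$ for every $M\leq2^{15s}$.
\end{lemma}

\begin{proof}
Write positions in base $256$, with $h=512s$ digits. The copies are indexed by the pairs $c=(Z,K)$ of disjoint subsets of $[h]$, each of size $2s$. Their number satisfies $r_0\leq\binom h{2s}^2\leq(256e)^{4s}$.

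For each $c$ we split the other $508s$ places into halves $I_c$ and $J_c$ so that
\begin{equation}\label{eq:design}
|I_c\cap J_{c'}|>2s\qquad\text{whenever }c\neq c'.
\end{equation}
Independent random splits achieve this. At least $504s$ places are split by both $c$ and $c'$. If places were assigned by fair coins, Hoeffding's inequality would bound the probability that (\ref{eq:design}) fails for $(c,c')$ by $\exp(-2(124s)^2/(504s))\leq e^{-61s}$. Conditioning on both splits being even costs a factor of at most $(h+1)^2$. Since $r_0^2\leq e^{53s}$, a union bound applies for large $s$.

Let $\Sigma=\{1,\dots,254\}$. Index rows and columns by the strings in $\Sigma^{254s}$ with the most common digit sum $\sigma$. There are $n\geq254^{254s}/O(s)$ of them. As inner indices take $M$ strings in $\Sigma^{2s}$ with a common digit sum $\sigma'$. This is possible because $254^{2s}/O(s)\geq2^{15s}$. The quantity $r_0\cdot254^{508s}$ counts the positions with exactly $2s$ digits $0$ and $2s$ digits $255$. By Stirling's formula it is $\Theta(N_0/s)$, so $r_0n^2\geq N_0/s^{O(1)}$.

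For $c=(Z,K)$, give each matrix entry the position with the following digits. Here $255-k$ is taken digit by digit.
\[
\begin{array}{l|cccc|c}
 & I_c & J_c & K & Z & \text{digit sum}\\ \hline
A_{ik}\text{, in the first vector} & i & 0 & k & 0 & \sigma+\sigma'\\
B_{kj}\text{, in the second vector} & 0 & j & 255-k & 0 & \sigma+510s-\sigma'\\
\text{output }(i,j) & i & j & 255 & 0 & 2\sigma+510s
\end{array}
\]
The first two positions add up to the third.

Conversely, suppose that the positions of $A_{ik}$ in copy $c$ and of $B_{k'j}$ in copy $c'$ add up to some output position. Every carry lowers the digit sum by $255$, so there are no carries. The two summands have $256s$ nonzero digits each, and their sum has $510s$. So their supports share exactly $2s$ places, and (\ref{eq:design}) forces $c=c'$.

The zero digits of the sum are then exactly those in $Z$, and a digit $255$ can occur only in $K$. An output position has $2s$ digits equal to $255$, so they fill $K$. Hence $k=k'$, and the sum is the position of output $(i,j)$ of copy $c$.

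This also shows that distinct entries of the $A$ matrices get distinct positions: add the position of an entry of $B$ that matches one of them, and apply the converse to both. The same holds for $B$. Setting all other inputs to $0$ completes the projection.
\end{proof}

Behrend \cite{Beh46} showed that there is a set $\Gamma_h\subseteq\{0,\dots,h-1\}$ of size $h^{1-o(1)}$ in which $g'+g''=2g$ implies $g'=g''=g$. Part (b) of the next fact is the construction of Ruzsa and Szemer\'edi \cite{RS78}.

\begin{fact}\label{fact:pack}
(a) The direct sum of $|\Gamma_h|$ copies of $\Conv_{N_0}$ is a projection of $\Conv_{2hN_0}$.
(b) $\MM^{h|\Gamma_h|}_{M,M}$ is a projection of the Boolean product of two $3hM\times3hM$ matrices.
\end{fact}

\begin{proof}
(a) Place both vectors of copy $g\in\Gamma_h$ at offset $2N_0g$, and read its outputs at offset $4N_0g$. Copies $g'$ and $g''$ contribute there only if $g'+g''=2g$.

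(b) Divide the matrices into $M\times M$ blocks. For $0\leq a<h$ and $g\in\Gamma_h$, place the two matrices of copy $(a,g)$ in blocks $(a,a+g)$ and $(a+g,a+2g)$. Read its product in block $(a,a+2g)$. Any contribution to that block has $g'+g''=2g$, so it comes from copy $(a,g)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:conv} and~\ref{thm:bmm}}\label{sec:derive}

\pparagraph{Removing the arbitrary gates.}
Suppose that a circuit with $u$ arbitrary gates computes $\MM^r_{n,M}$. Under the distribution of Theorem~\ref{thm:tech}, some vector of values for these gates occurs with probability at least $2^{-u}$. Replace the gates by these constants. The resulting $\AND/\OR/\mathsf{NOT}$ circuit is correct with probability at least $2^{-u}$. So if $1\leq u\leq r/(\Lambda M^2)$, the circuit has more than
\begin{equation}\label{eq:size}
(rn^22^t)^{1-2/\lambda}/\Lambda
\end{equation}
wires.

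\pparagraph{Parameters.}
Given $\delta\in(0,1)$, put
\[
\lambda=\lceil10^7/\delta^2\rceil,\qquad
\gamma=\frac{15\delta}{16384\log(200\lambda^2)},\qquad
\eps=\frac{\gamma}{10C_0}.
\]
Then $12/\lambda\leq\gamma\leq\delta/1000$ and $\eps=\Omega(\delta/\log(2/\delta))$. For large $N$, put
\[
s=\left\lfloor\frac{\delta\log N}{16384}\right\rfloor,\qquad
t=\left\lfloor\frac{15s}{\log(200\lambda^2)}\right\rfloor,\qquad
M=(200\lambda^2)^t.
\]
Then $2^t=\Theta(N^\gamma)$ and $M\leq2^{15s}\leq N^{\delta/1000}$. In both applications below, $rn^2M\leq N^3$. So for depth $d\leq\eps\log N/\log\log N$ we have $\Lambda\leq N^{2C_0\eps}=N^{\gamma/5}$.

\pparagraph{Convolution: proof of Theorem~\ref{thm:conv}.}
Here $N_0=256^{512s}\leq N^{\delta/4}$. Apply Lemma~\ref{lem:cw}, and then Fact~\ref{fact:pack}(a) with $h=\lfloor N/(2N_0)\rfloor$. They show that $\MM^r_{n,M}$ is a projection of $\Conv_N$, where
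\[
r=r_0|\Gamma_h|\geq N^{1-\delta/4-o(1)}\qquad\text{and}\qquad rn^2\geq N^{1-o(1)}.
\]
Thus $\lceil N^{1-\delta}\rceil\leq r/(\Lambda M^2)$. Since $(1+\gamma)(1-2/\lambda)\geq1+\gamma/2$, the bound (\ref{eq:size}) is at least $N^{1+\gamma/2-\gamma/5-o(1)}\geq N^{1+\eps}$. \qed

\pparagraph{Matrix product: proof of Theorem~\ref{thm:bmm}.}
Apply Fact~\ref{fact:pack}(b) with $h=\lfloor N/(3M)\rfloor$. This gives $n=M$ and $rn^2\geq N^{2-o(1)}$, so
\[
r/(\Lambda M^2)\geq N^{2-o(1)}/(\Lambda M^4)\geq\lceil N^{2-\delta}\rceil.
\]
Since $(2+\gamma)(1-2/\lambda)\geq2+\gamma/2$, the bound (\ref{eq:size}) is at least $N^{2+\gamma/2-\gamma/5-o(1)}\geq N^{2+\eps}$. \qed

\end{document}
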